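\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\fl}{^{\flat}}

\begin{document}
\title[Failure of asymptotic completeness for Hartree-Fock equations]{Failure of asymptotic completeness for the repulsive Hartree-Fock equations in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q40, 35Q55, 35P25 (primary), 35B40 (secondary)}
\keywords{Hartree-Fock equations, asymptotic completeness, weakly localized states}

\begin{abstract}
We prove that finite energy solutions of the repulsive Hartree-Fock equations in $\R^3$ need not scatter. For two particles with interaction $|x|^{-\gamma}$, $0<\gamma<2$, and for any number $N\geq2$ of particles when $1\leq\gamma<2$, we construct smooth orthonormal data for which one orbital stays in the region $|x|\lesssim\sqrt t$ as $t\to\infty$. The Coulomb case is included. No phase correction restores scattering. After rescaling, the data are arbitrarily small in any Sobolev space, and for this the restriction $\gamma<2$ is sharp. As a consequence, we obtain solutions whose Fourier-Lebesgue norms grow polynomially. In our solutions the spatial tail of one orbital acts on another orbital as an infinite sequence of alternating-gradient lenses.
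\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation and physical context}
The time-dependent Hartree-Fock equations describe $N$ fermions whose wave function is constrained to be a Slater determinant. Each orbital moves in the field of the others, and the exchange term removes its interaction with itself. If the force is repulsive and there is no external potential, nothing seems able to hold a particle back. One therefore expects every finite energy solution to disperse like a free wave, up to a correction of the phase when the force has long range. This property is called asymptotic completeness. It holds for the linear many-body Coulomb problem that the equations approximate \cite{De}. We show that it fails for the Hartree-Fock equations.

\subsection{Hartree-Fock equations}
Let $K(x)=|x|^{-\gamma}$. We consider the repulsive system
\begin{equation}\label{hf}
i\partial_t\psi_j+\tfrac12\Delta\psi_j=\sum_{l=1}^N\big(K*|\psi_l|^2\big)\psi_j-\sum_{l=1}^N\big(K*(\overline{\psi_l}\psi_j)\big)\psi_l,\qquad \psi(0)=\psi_0,
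\end{equation}
for $\psi=(\psi_1,\dots,\psi_N):\R\times\R^3\to\mathbb C^N$. The case $\gamma=1$ is the \textbf{Coulomb potential}. Dropping the last sum gives the \textbf{reduced Hartree-Fock equations}, which for $N=1$ become the scalar \textbf{Hartree equation}.

Bhimani and Haque \cite{BH} solved \eqref{hf} globally in $L^p\cap L^2$ for $\gamma<1$ and in $\widehat L^p\cap L^2$ for $\gamma<3/2$, for all $1\leq p\leq\infty$. Here $\|f\|_{\widehat L^p}=\|\widehat f\|_{L^{p'}}$, and in the first case it is the profile $e^{-it\Delta/2}\psi(t)$ that stays in $L^p$. Their bounds come from Gronwall's lemma and leave the large time behaviour open.

What is known about that behaviour changes at the mass-critical exponent $\gamma=2$. For $2<\gamma<3$ all finite energy solutions scatter: see Ginibre-Velo \cite{GV} for the Hartree equation and Tarulli-Venkov \cite{TV} for \eqref{hf}. Ma-Miao-Rosenzweig-Zheng \cite{MMRZ} recently proved scattering in $L^2$ for the Hartree equation with $\gamma=2$.

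For $\gamma<2$ the classical results and their recent extensions ask the data to decay in space. For the Hartree equation, Hayashi-Tsutsumi \cite{HT} proved scattering for weighted data when $\gamma>1$. Modified scattering for $\gamma=1$ was proved for small weighted data by Hayashi-Naumkin \cite{HN}, and for all data in $H^1$ with finite variance by Xie \cite{Xie}. For \eqref{hf}, Wada treated large weighted data when $\gamma>4/3$ \cite{Wa1} and small weighted data when $\gamma=1$ \cite{Wa2}. Kawamoto-Lee-Yang-You \cite{KLYY} described the small data Coulomb asymptotics in infinite rank.

This leaves a basic question: for $\gamma<2$, does \eqref{hf} scatter, in some modified sense, in the space given by its conservation laws? The answer is no. We write $H^\infty=\bigcap_sH^s$, $H^{0,\sigma}=\{f:\langle x\rangle^\sigma f\in L^2\}$ and
\[
\sigma_\gamma=\frac{2-\gamma}{8-2\gamma}.
\]

\begin{theorem}[A trapped orbital]\label{main}
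Assume one of the following:
\begin{itemize}
\item $N=2$ and $0<\gamma<2$;
\item $N\geq2$ and $1\leq\gamma<2$.
\end{itemize}
Let $0\leq\sigma<\sigma_\gamma$. There are $\delta_0>0$ and an orthonormal family $\psi_0\in(H^\infty\cap H^{0,\sigma})^N$ such that the global solution of \eqref{hf} has the following properties for $t\geq1$ and all $s,M\geq0$.
\begin{enumerate}
\item The first orbital has the form
\[
\psi_1(t,x)=t^{-3/4}\,U\big(t,x/\sqrt t\big)+r_1(t,x),\qquad \|r_1(t)\|_{H^s}\leq C_{s,M}\,t^{-M},
\]
where $\|U(t)\|_{L^2}=1$ and $\{U(t):t\geq1\}$ is bounded in the Schwartz space.
\item The other orbitals stay away from it:
\[
\|\psi_j(t)\|_{L^2(|x|\leq t^{1/2+\delta_0})}\leq C_M\,t^{-M},\qquad 2\leq j\leq N.
\]
\end{enumerate}
\end{theorem}

Thus the whole mass of one particle has asymptotic velocity zero. In particular $\|\psi_1(t)\|_{L^\infty}\asymp t^{-3/4}$, whereas localized free waves decay like $t^{-3/2}$.

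\begin{theorem}[Failure of scattering and of modified scattering]\label{noscat}
Let $\psi$ be the solution in Theorem \ref{main}. There are no $f\in(L^2)^N$, times $s_n\to\infty$ and measurable functions $\Theta_n$ with values in the unitary $N\times N$ matrices such that
\[
\|\widehat\psi(s_n,\xi)-\Theta_n(\xi)f(\xi)\|_{L^2_\xi}\to0\qquad\text{or}\qquad
\|s_n^{3/2}\psi(s_n,s_n\xi)-\Theta_n(\xi)f(\xi)\|_{L^2_\xi}\to0 .
\]
For every $s\geq0$, the same failure occurs for data which are arbitrarily small in $H^s\cap H^{0,\sigma}$.
\end{theorem}

\begin{Remark}\label{sharp}
\begin{enumerate}
\item Theorem \ref{noscat} excludes linear scattering and every phase correction. Its proof excludes any asymptotic dynamics that preserves an integrable velocity density, such as the resonant flow of \cite{KLYY}. So the small data Coulomb theorems of \cite{Wa2,KLYY} become false if the weights are removed. For $\gamma=1$ we have $\sigma_\gamma=1/6$.
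\item The bound $\gamma<2$ is sharp. For $\gamma=2$ the nonlinearity maps $(L^4_tL^3_x)^3$ to $L^{4/3}_tL^{3/2}_x$, so small $L^2$ data scatter by the Strichartz estimates. For $2<\gamma<3$ see \cite{TV}.
\end{enumerate}
\end{Remark}

We next return to the spaces of \cite{BH}.

\begin{theorem}[Growth in $L^p$ and $\widehat L^p$]\label{growth}
Let $N,\gamma$ be as in Theorem \ref{main} and let $\frac{12-3\gamma}{7-2\gamma}<p\leq\infty$. The data in Theorem \ref{main} can be chosen in $(L^p\cap\widehat L^p\cap L^2)^N$. If $p<2$, then for large $t$
\[
\|e^{-it\Delta/2}\psi_1(t)\|_{L^p}\gtrsim\|\psi_1(t)\|_{\widehat L^p}\gtrsim t^{\frac32(\frac1p-\frac12)}.
\]
\end{theorem}

So the global bounds of \cite{BH} cannot be made uniform in time. Table \ref{table} compares our results with the positive ones.

\begin{table}[ht]
\caption{\textbf{Large time behaviour of \eqref{hf}}}\label{table}
\begin{tabular}{|c|c|c|c|}
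\hline
$\gamma$ & $N$ & \textbf{Data} & \textbf{Result}\\
\hline
$(0,2)$ & $2$ & $H^\infty\cap H^{0,\sigma}$, $\sigma<\sigma_\gamma$ & scattering can fail (Theorem \ref{noscat})\\
\hline
$[1,2)$ & $\geq2$ & $H^\infty\cap H^{0,\sigma}$, $\sigma<\sigma_\gamma$ & scattering can fail (Theorem \ref{noscat})\\
\hline
$1$ & any & small in $H^2\cap H^{0,2}$ & modified scattering \cite{KLYY}\\
\hline
$2$ & any & small in $L^2$ & scattering (Remark \ref{sharp})\\
\hline
$(2,3)$ & any & $H^1$ & scattering \cite{TV}\\
\hline
\end{tabular}
\end{table}

\subsection{Comments on the results and the method}
\begin{enumerate}
\item The closest earlier example is linear. Yafaev \cite{Ya} showed that asymptotic completeness can fail for short range time-dependent potentials. Non-scattering states which spread no faster than $\sqrt t$ are called \textbf{weakly localized} in the theory of Liu-Soffer \cite{LS}. Soffer-Wu \cite{SW} constructed such states with a self-similar external potential, and asked whether a purely nonlinear equation can have them. Examples for focusing nonlinear Schr\"odinger equations appeared very recently \cite{WL}. In Theorem \ref{main} the equation is repulsive, autonomous and translation invariant. See also \cite{Ch} for a failure of modified scattering with a fixed profile for the cubic equation on the line.

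\item The mechanism is as follows. An orbital does not repel itself, so $\psi_1$ keeps the width $\sqrt t$ if it meets a lens of strength $1/t$ once on each dyadic time interval. A piece of $\psi_2$ of mass $m$, passing at distance $L$ with speed $W$, is a lens of strength $mL^{-\gamma-1}/W$. It moves almost on a straight line if $W^2\gg L^{-\gamma}$. With $L$ slightly above $t^{1/2}$ and $W=t^{-\gamma/4}$, the mass needed is roughly $t^{-(2-\gamma)/4}$. This is summable over dyadic times exactly when $\gamma<2$. The piece starts at distance $Wt=t^{1-\gamma/4}$, which explains $\sigma_\gamma$.

\item The Coulomb potential is harmonic away from its source, so each lens defocuses in some direction. We alternate two kinds of lenses to focus in all directions. This is the \textbf{alternating-gradient} principle of Courant-Livingston-Snyder \cite{CLS}.

\item The potential of $\psi_1$ has size $t^{-\gamma/2}$, which is not integrable, so a direct stability estimate would lose a factor $\exp(Ct^{1-\gamma/2})$. We avoid this in two ways. The lenses are aimed using the true field of $\psi_1$, through Schauder's theorem. The remaining linear feedback comes from the exchange term, and a discrete symmetry reduces it to a multipole of high order. The other tools are classical: WKB expansions, linear invariants of quadratic Hamiltonians, and a backward construction followed by compactness, as in Merle \cite{Me}.
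\end{enumerate}

Section \ref{pre} contains the symmetry, a moment estimate and the construction of the passing pieces, which we call beams. Theorem \ref{main} is proved in Subsections \ref{fixed}--\ref{limit} for $N=2$ and in Subsection \ref{many} for $N\geq3$. Theorems \ref{noscat} and \ref{growth} are proved in Subsection \ref{cons}. Section \ref{fr} lists what remains open.

\section{Preliminaries and key ingredients}\label{pre}
\noindent\textbf{Notations and known results.} Throughout, $0<\gamma<2$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^3)$, and $p_\nu=-i\partial_\nu$ for $\nu=1,2,3$. The symbol $O(t^{-\infty})$ denotes a quantity bounded by $C_Mt^{-M}$ for every $M$. We fix a radial $\phi\in C_c^\infty(\{|x|<1\})$ with $\|\phi\|_2=1$. We also fix a smooth radial $\chi$ with $0\leq\chi\leq1$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. For $\varrho>0$ put
\[
K_\varrho(x)=\big(1-\chi(x/c_0\varrho)\big)K(x).
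\]
Here $c_0=1/16$, except in Subsection \ref{many}, where $c_0$ is smaller. Then $0\leq K_\varrho\leq K$ and
\begin{equation}\label{Kr}
K_\varrho(x)=K(x)\ \text{ for }|x|\geq\varrho/8,\qquad |\partial^\alpha K_\varrho(x)|\lesssim_\alpha(\varrho+|x|)^{-\gamma-|\alpha|}.
\end{equation}

We use two forms of \eqref{hf}. Put $B[g]f=(K*|g|^2)f-(K*(\overline gf))g$. Since $B[g]g=0$, the system reads
\begin{equation}\label{Bform}
i\partial_t\psi_j=\Big(-\tfrac12\Delta+\sum_{l\neq j}B[\psi_l]\Big)\psi_j .
\end{equation}
We have $\langle f,B[g]f\rangle=\frac12\iint K(x-y)|f(x)g(y)-f(y)g(x)|^2\,dx\,dy$. By Hardy's inequality, $B[g]$ is therefore self-adjoint on $L^2$ and $0\leq B[g]\leq C\|g\|_{H^1}^2$. The second form is
\begin{equation}\label{Vform}
i\partial_t\psi=\big(-\tfrac12\Delta+\cV\big)\psi,\qquad \cV_{jl}=\delta_{jl}\,K*|\psi|^2-K*(\psi_j\overline{\psi_l}).
\end{equation}
The matrix $\cV(t,x)$ is Hermitian and $\|\cV\|_\infty\lesssim\|\psi\|_{H^1}^2$.

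\begin{proposition}\label{gwp}
For $\psi_0\in(L^2)^N$, \eqref{hf} has a unique solution in $C(\R;L^2)\cap L^{8/\gamma}_{loc}(\R;L^{12/(6-\gamma)})$. It depends continuously on $\psi_0$ in $C(I;L^2)$ for every compact interval $I$, and the inner products $\langle\psi_j,\psi_l\rangle$ are conserved. For integers $s\geq1$, $H^s$ regularity is propagated and the energy
\[
\tfrac12\|\nabla\psi\|_2^2+\sum_{j<l}\langle\psi_j,B[\psi_l]\psi_j\rangle
\]
is conserved.
\end{proposition}

This is the standard $L^2$ theory; see \cite[Proposition 2.4]{BH} and the references there. Continuity and propagation of regularity follow by applying the same trilinear Strichartz estimate to differences and derivatives.

Since $K\in L^{3/2}+L^\infty$, the inequalities of Young and H\"older give
\begin{equation}\label{tri}
\|K*(fg)\|_\infty\lesssim\|f\|_{L^2\cap L^3}\|g\|_{L^2\cap L^\infty},\qquad
\|(K*|f|^2)g\|_2\lesssim\|f\|_2\|f\|_{L^2\cap L^3}\|g\|_{L^2\cap L^\infty}.
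\end{equation}

\subsection{A discrete symmetry}
Let $q\geq2$ be an integer. With $z=x_1+ix_2$, define the isometry
\[
S(z,x_3)=(e^{i\pi/2q}z,-x_3),
\]
which has order $4q$. We call $f$ \emph{invariant} if $f\circ S=f$. By uniqueness, \eqref{hf} preserves the conditions $\psi_1\circ S=\psi_1$ and $\psi_j\circ S=i\psi_j$ for $j\geq2$.

\begin{Lemma}\label{multi}
\begin{enumerate}
\item The invariant polynomials of degree at most two are spanned by $1$, $x_1^2+x_2^2$ and $x_3^2$.
\item Let $f\in L^1$ satisfy $f\circ S=\pm if$, and let $\varrho\geq2\ell\geq1$. Suppose that $f$ is supported in $\{|y|\leq\ell\}$ and $|x|\geq\varrho$, or that $f$ is supported in $\{|y|\geq\varrho\}$ and $|x|\leq\ell$. Then
\[
|(K*f)(x)|\lesssim_q(\ell/\varrho)^q\|f\|_1 .
\]
\end{enumerate}
\end{Lemma}
\begin{proof}[{\bf Proof}]
Composition with $S$ multiplies $z^a\overline z^{\,b}x_3^c$ by $e^{i\pi(a-b)/2q}(-1)^c$. In degree at most two this factor is $1$ only if $a=b$ and $c$ is even. This proves (1).

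The factor is $\pm i$ only if $a-b\equiv q\pmod{2q}$, which forces $a+b\geq q$. Hence $f$ annihilates all polynomials of degree less than $q$ when it has compact support. In the first case of (2), the bound follows by expanding $K(x-y)$ in $y$. In the second case, $K*f$ is smooth in $\{|x|<\varrho\}$ and $(K*f)\circ S=\pm i\,K*f$. Its Taylor polynomial of degree $q-1$ at the origin therefore vanishes. Its derivatives of order $q$ are $O(\varrho^{-\gamma-q}\|f\|_1)$ for $|x|\leq\ell$, and the bound follows.
\end{proof}

\subsection{Propagation of moments}
Consider
\begin{equation}\label{lin}
i\partial_tw=\Big(-\tfrac12\Delta+a_0(t)+\tfrac12\sum_{\nu=1}^3a_\nu(t)x_\nu^2+R(t,x)\Big)w
\end{equation}
on a compact interval $I$. We assume that $a_0,\dots,a_3$ are real and continuous, and that $R$ is real and continuous in $t$ with values in $C_b^\infty$. The flow is then unitary on $L^2$ and preserves the Schwartz space \cite{Fu}.

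\begin{Lemma}\label{mom}
Let $w$ be a Schwartz solution of \eqref{lin}. Let $h$ be a real solution of $\ddot h+a_\nu h=0$, and put $Z(t)=h(t)p_\nu-\dot h(t)x_\nu-c$ with $c\in\R$. Suppose that for some $\rho>0$ and $t'\in I$,
\[
\|Z(t')^jw(t')\|_2\leq C_j\rho^j\quad(j\geq0),\qquad
\int_I|h|^j\|\partial_\nu^jR\|_\infty\,dt\leq C_j\rho^j\quad(j\geq1).
\]
Then $\|Z(t)^jw(t)\|_2\leq C_j'\rho^j$ on $I$, where $C_j'$ depends only on $C_0,\dots,C_j$.
\end{Lemma}
\begin{proof}[{\bf Proof}]
The equation for $h$ says that $Z$ commutes with \eqref{lin} when $R=0$. Also
\[
[Z^j,R]=\sum_{l=1}^j\binom jl(-ih)^l(\partial_\nu^lR)Z^{j-l}.
\]
Duhamel's formula and induction on $j$ give the claim.
\end{proof}

\subsection{Beams}\label{beams}
Put $\beta=(2-\gamma)/4$, so that $\sigma_\gamma=2\beta/(4-\gamma)$. Given $0\leq\sigma<\sigma_\gamma$, fix $0<\delta<\beta/4$ so small that
\begin{equation}\label{mu}
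\mu:=\beta-(\gamma+1)\delta\qquad\text{satisfies}\qquad\sigma<\frac{2\mu}{4-\gamma}.
\end{equation}
Set $\lambda=\frac12+\delta$ and
\[
t_k=4^k,\qquad L_k=t_k^\lambda,\qquad W_k=t_k^{-\gamma/4},\qquad\eta_k=W_k^{-2}L_k^{-\gamma}=t_k^{-\gamma\delta}.
\]
For an orthonormal pair of vectors $\mathbf n,\mathbf e$, define
\[
x_k(t)=L_k\mathbf n+W_k(t-t_k)\mathbf e,\qquad D_k(t)=|x_k(t)|,\qquad
\cB_k(t)=\{x:|x-x_k(t)|\leq\eta_k^{1/2}D_k(t)\}.
\]
Since $2\gamma\delta<\beta$, direct computation gives
\begin{equation}\label{par}
\frac{L_k}{W_kt_k}=t_k^{\delta-\beta},\qquad\eta_k^2W_kL_k\geq t_k^\delta,\qquad
\int_\R D_k^{-\gamma-j}\,dt=C_j\,\eta_kW_kL_k^{1-j}\quad(j\geq1).
\end{equation}
For $t\geq1$ we also have
\begin{equation}\label{dist}
D_k(t)\geq\tfrac12t^{\lambda},\qquad\text{and}\qquad D_k(t)\geq\tfrac12t^{1-\gamma/4}\ \text{ if }t\notin(t_k/2,2t_k).
\end{equation}

The next proposition produces a wave which follows the line $x_k(t)$. Its error keeps decaying in $t$ long after the time $t_k$, which will be essential.

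\begin{proposition}\label{beam}
Let $T\geq2t_k$. Let $\Phi\in C([1,T];C_b^\infty)$ be real, with
\begin{equation}\label{Phi}
\|\partial^\alpha\Phi(t)\|_\infty\leq C_\alpha D_k(t)^{-\gamma-|\alpha|}\qquad\text{for all }\alpha.
\end{equation}
If $k$ is large, the equation $i\partial_tw=(-\frac12\Delta+\Phi)w$ has a solution on $[1,T]$ such that $\|w(t)\|_2=1$, $w(T)$ is smooth and supported in $\cB_k(T)$, and
\[
\|w(t)\|_{H^s}\leq C_s,\qquad\|w(t)\|_{L^2(\R^3\setminus\cB_k(t))}\leq C_Mt^{-M}
\]
for all $s,M$. The constants, and the lower bound on $k$, depend only on $\gamma$, $\delta$ and the $C_\alpha$. The map $\Phi\mapsto w(T)$ is continuous with values in $L^2$.
\end{proposition}
\begin{proof}[{\bf Proof}]
We omit the index $k$ from $L,W,\eta,D$.

$\bullet$ \textbf{Step 1: Rays.} For $t\geq t_k$ put $\tau(t)=t-t_k+L/W$, so that $D\leq W\tau\leq\sqrt2D$. For $\xi\in\R^3$ solve
\[
\ddot X=-\nabla\Phi(t,X),\qquad X(t_k,\xi)=x_k(t_k)+L\xi,\qquad\dot X(t_k,\xi)=W(\mathbf e+\xi).
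\]
Write $X=x_k(t)+W\tau Y$ and $G(t,Y)=W^{-1}(\nabla\Phi)(t,x_k(t)+W\tau Y)$. Then
\[
Y(t,\xi)=\xi-\int_{t_k}^t\frac{t-t'}{\tau(t)}\,G(t',Y(t',\xi))\,dt',\qquad
\frac{\dot X(t,\xi)}W=\mathbf e+\xi-\int_{t_k}^tG(t',Y(t',\xi))\,dt'.
\]
By \eqref{Phi} and \eqref{par}, $\int\|\partial_Y^\alpha G\|_\infty\,dt\lesssim_\alpha\eta$. Since $0\leq t-t'\leq\tau(t)$ and $\eta$ is small, differentiation in $\xi$ and induction give
\begin{equation}\label{rays}
|\partial_\xi^\alpha(Y-\xi)|+|\partial_\xi^\alpha(W^{-1}\dot X-\mathbf e-\xi)|\lesssim_\alpha\eta .
\end{equation}
So $Y(t,\cdot)$ is a diffeomorphism of $\R^3$, and all derivatives of it and of its inverse are uniformly bounded. The method of characteristics now gives a solution of $\partial_t\varphi+\frac12|\nabla\varphi|^2+\Phi=0$ on $[t_k,T]\times\R^3$ with $\nabla\varphi(t,X)=\dot X$ and
\[
\varphi(t_k,x)=W\,\mathbf e\cdot y+\frac{W|y|^2}{2L},\qquad y=x-x_k(t_k).
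\]

$\bullet$ \textbf{Step 2: The times $t\geq t_k$.} Define a unitary operator $J_t$ by
\[
(J_tA)(X(t,\xi))=e^{i\varphi(t,X(t,\xi))}\big(\det\partial_\xi X(t,\xi)\big)^{-1/2}A(\xi).
\]
The equation for $\varphi$ and Liouville's formula give
\[
\big(i\partial_t+\tfrac12\Delta-\Phi\big)J_tA=J_t\big(i\partial_tA+(W\tau)^{-2}\mathcal L_tA\big).
\]
Here $\mathcal L_t$ is $\frac12\Delta_Y$ written in the coordinates $\xi$ and conjugated by $(\det\partial_\xi Y)^{1/2}$. It is a second order differential operator, and by \eqref{rays} its coefficients are bounded with all derivatives. Put
\[
A_0(\xi)=\eta^{-3/2}\phi(\xi/\eta),\qquad A_{j+1}(t)=-i\int_t^T(W\tau(t'))^{-2}\mathcal L_{t'}A_j(t')\,dt',
\]
and let $w$ be the exact solution with $w(T)=J_TA_0$. Continuous dependence of $w(T)$ on $\Phi$ follows from that of the rays.

Let $\epsilon(t)=(\eta^2W^2\tau)^{-1}$. Then $-\dot\epsilon=(\eta W\tau)^{-2}$. For $t\geq t_k$ we have $\eta^2W\geq t^{-2\gamma\delta-\gamma/4}\geq t^{-1/2}$, so $\epsilon(t)\leq2t^{-\delta}$ by \eqref{dist}. By induction, each $A_j$ is supported in $\{|\xi|\leq\eta\}$ and
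\[
\|\partial^\alpha A_j(t)\|_2\lesssim_{\alpha,j}\eta^{-|\alpha|}\epsilon(t)^j .
\]
The function $w_M=J_t\sum_{j<M}A_j$ equals $w$ at time $T$. It solves the equation up to $(W\tau)^{-2}J_t\mathcal L_tA_{M-1}$, whose norm is $O(|\dot\epsilon|\epsilon^{M-1})$. Therefore
\begin{equation}\label{wkb}
\|w(t)-w_M(t)\|_2\lesssim_Mt^{-\delta M},\qquad t_k\leq t\leq T.
\end{equation}
By \eqref{rays}, $w_M(t)$ is supported in $\{|x-x_k(t)|\leq C\eta D(t)\}\subset\cB_k(t)$. This proves the localization for $t\geq t_k$.

$\bullet$ \textbf{Step 3: The times $t'\leq t_k$.} Let $\widetilde w$ be the exact solution equal to $w_M$ at time $t_k$. By \eqref{wkb}, $\|w(t')-\widetilde w(t')\|_2\lesssim t_k^{-\delta M}$. We apply Lemma \ref{mom} on $[t',t_k]$ with $R=\Phi$, $\rho=\eta D(t')$ and
\[
Z(t)=x_\nu-x_{k,\nu}(t')-(t-t')p_\nu .
\]
At time $t_k$ we have
\[
e^{-i\varphi}Z e^{i\varphi}=\big(1-(t_k-t')W/L\big)y_\nu-(t_k-t')p_\nu .
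\]
The function $e^{-i\varphi}w_M(t_k)$ is supported in $\{|y|\leq\eta L\}$, and each derivative of it costs $(\eta L)^{-1}\leq\eta W$. Since $W(t_k-t')\leq D(t')$, this gives $\|Z(t_k)^jw_M(t_k)\|_2\lesssim\rho^j$. Moreover, by \eqref{par},
\[
\int_{t'}^{t_k}(t-t')^jD(t)^{-\gamma-j}\,dt\lesssim\eta\,D(t')^j(WL)^{1-j}\leq\rho^j\qquad(j\geq1).
\]
Hence $\||x-x_k(t')|^j\widetilde w(t')\|_2\lesssim(\eta D(t'))^j$ for all $j$. The norm of $w(t')$ outside $\cB_k(t')$ is thus $O(\eta^{j/2}+t_k^{-\delta M})$. As $j$ and $M$ are arbitrary and $t'\leq t_k$, the localization follows.

$\bullet$ \textbf{Step 4: Sobolev bounds.} By \eqref{rays}, all derivatives of $\varphi(T)$ of positive order are bounded on the support of $w(T)$. Each derivative of the amplitude costs $(\eta W\tau(T))^{-1}\leq1$. So $\|w(T)\|_{H^s}\lesssim_s1$. Lemma \ref{mom} with $Z=p_\nu$ and $\rho=1$, together with \eqref{par}, extends this to $[1,T]$.
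\end{proof}

\section{Proofs of the main results}

\begin{Remark}[Strategy of proof]
Let $N=2$ until Subsection \ref{many}. We proceed in four steps.
\begin{enumerate}
\item[(i)] We find a solution which, at a large time $T$, consists of a bump $\psi_1$ of width $\sqrt T$ and a finite sum $\psi_2$ of beams.
\item[(ii)] We show that, as long as $\psi_2$ is close to the beams, its field near the origin confines a comparison wave $u$ to the scale $\sqrt t$.
\item[(iii)] We show by a backward bootstrap that $\psi_1$ is close to $u$ and $\psi_2$ is close to the beams, uniformly in $T$.
\item[(iv)] We let $T\to\infty$.
\end{enumerate}
\end{Remark}

\subsection{The solution on a finite interval}\label{fixed}
Fix an integer $q\geq2/\delta$ in the definition of $S$. Let $\vartheta\in(0,\pi/2)$ satisfy $\cos^2\vartheta=\gamma/(2\gamma+2)$. For the $k$-th beam we take $\mathbf e=(0,1,0)$ and
\[
\mathbf n=(1,0,0)\ \text{ if $k$ is even},\qquad\mathbf n=(\cos\vartheta,0,\sin\vartheta)\ \text{ if $k$ is odd}.
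\]
Put $\kappa=(10-\gamma)/6$ and $c_\gamma=\gamma\int_\R(1+s^2)^{-1-\gamma/2}ds$. Given integers $n>k_0$, let $T=2t_n$ and define the masses
\begin{equation}\label{mass}
m_k=\frac{2\kappa}{\gamma c_\gamma}\,\frac{W_kL_k^{\gamma+1}}{t_k}=\frac{2\kappa}{\gamma c_\gamma}\,t_k^{-\mu}\quad(k_0<k\leq n),\qquad m_{k_0}=1-\sum_{k_0<k\leq n}m_k .
\end{equation}
The beam $k_0$ serves only to normalize $\psi_2$.

We fix $k_0$, independently of $n$, so large that $m_{k_0}>0$, that $\eta_{k_0}^{1/2}\leq1/2$, and that Proposition \ref{beam} applies to the potentials \eqref{Phik} below. We also require the balls
\[
S^j\cB_k(T),\qquad0\leq j<4q,\quad k_0\leq k\leq n,
\]
to be pairwise disjoint. This holds for large $k_0$. Indeed, for fixed $k$ the centres have distinct azimuths and lie at distance at least $D_k(T)\cos\vartheta$ from the $x_3$-axis. For different $k$, \eqref{par} gives $D_k(T)=(1+o(1))W_k(T-t_k)$ as $k_0\to\infty$, and $W_k(T-t_k)\geq4^{\gamma/4}W_{k+1}(T-t_{k+1})$.

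From now on, no constant depends on $n$. Note that $\sum_km_k^{1/2}\lesssim1$.

Let $\mathcal E=\{f\in L^2:f\circ S=if,\ \|f\|_2\leq1\}$. For $f\in\mathcal E$ let $\psi$ solve \eqref{hf} with
\[
\psi_1(T,x)=T^{-3/4}\phi(x/\sqrt T),\qquad\psi_2(T)=f.
\]
By \eqref{Kr} and $\|\psi_1\|_2=1$, the invariant potentials
\begin{equation}\label{Phik}
\Phi_k(t)=K_{D_k(t)}*|\psi_1(t)|^2
\end{equation}
satisfy \eqref{Phi}, with constants independent of $k$ and $f$. Let $w_k$ be given by Proposition \ref{beam}, and put
\[
v_k=\Big(\frac{m_k}{4q}\Big)^{1/2}\sum_{j=0}^{4q-1}i^{-j}\,w_k\circ S^j,\qquad v=\sum_{k=k_0}^nv_k .
\]
Then $v_k\circ S=iv_k$ and $i\partial_tv_k=(-\frac12\Delta+\Phi_k)v_k$. The supports are disjoint at time $T$, so $\|v_k(t)\|_2^2=m_k$ and $\|v(T)\|_2=1$.

\begin{Lemma}\label{schauder}
There is $f\in\mathcal E$ such that $\psi_2(T)=v(T)$. The corresponding solution is orthonormal, belongs to $C(\R;H^\infty)$, and satisfies $\sup_t\|\psi(t)\|_{H^1}\lesssim1$.
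\end{Lemma}
\begin{proof}[{\bf Proof}]
The map $f\mapsto v(T)$ sends the closed convex set $\mathcal E$ to itself. It is continuous by Propositions \ref{gwp} and \ref{beam}. Its range is bounded in $H^1$ and consists of functions supported in $\{|x|\leq4T\}$, so it is precompact in $L^2$. Schauder's theorem gives a fixed point.

The orbitals have norm one, and they are orthogonal by symmetry. At time $T$ they are smooth, compactly supported and bounded in $H^1$. Conservation of the energy, whose terms are nonnegative, gives the last assertion.
\end{proof}

We fix this solution. Let $v_k\fl$ be the restriction of $v_k$ to the $S$-invariant set $\bigcup_jS^j\cB_k(t)$, and let $v\fl=\sum_kv_k\fl$. By Proposition \ref{beam} and \eqref{dist},
\begin{equation}\label{vflat}
\begin{gathered}
\sum_k\|v_k\|_{H^s}\lesssim_s1,\qquad\sum_k\|v_k-v_k\fl\|_2=O(t^{-\infty}),\\
\operatorname{supp}v_k\fl\subset\{|x|\geq\tfrac12D_k(t)\}\subset\{|x|\geq\tfrac14t^\lambda\}.
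\end{gathered}
\end{equation}

\subsection{Alternating-gradient focusing}\label{lens}
Put $\ell(t)=t^{1/2+\delta/4}$. Let $T_0\geq2t_{k_0}$ be so large that $\ell(t)\leq t^\lambda/16$ for $t\geq T_0$, and assume $T>T_0$. We shall enlarge $T_0$ once; this does not affect the constants. Define
\[
\Psi(t)=K_{t^\lambda}*|\psi_2(t)|^2,\qquad b(t)=\int(t^\lambda+|y|)^{-\gamma-2}|\psi_2(t,y)|^2\,dy .
\]
The function $\Psi$ is invariant. By Lemma \ref{multi}(1), its second order Taylor polynomial at the origin is
\[
Q(t,x)=\Psi(t,0)+\tfrac12\sum_\nu a_\nu(t)x_\nu^2,\qquad a_1=a_2 .
\]
By \eqref{Kr}, $|a_\nu|\lesssim b\leq t^{-1}$. Put
\[
R=\chi(x/\ell)(\Psi-Q),\qquad V=Q+R,
\]
and let $u$ solve
\[
i\partial_tu=(-\tfrac12\Delta+V)u,\qquad u(T)=\psi_1(T).
\]
Then $u$ is invariant, and $V=\Psi$ for $|x|\leq\ell$. The error is
\[
r=(r_1,r_2)=(\psi_1-u,\ \psi_2-v),\qquad r(T)=0 .
\]
We work on an interval $[t_*,T]\subset[T_0,T]$ on which
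\begin{equation}\label{boot}
\|r(t)\|_2\leq t^{-4}.
\end{equation}
No constant will depend on $t_*$. Let $I_k=[t_k/2,2t_k]$. The intervals $I_k$ with $k_0<k\leq n$ tile $[2t_{k_0},T]$.

\begin{Lemma}\label{hill}
Assume \eqref{boot}. Then $\int_{I_k\cap[t_*,T]}t\,b(t)\,dt\lesssim1$ for all $k$. If $\ddot h+a_\nu h=0$, the vector $\mathbf h(t)=(t^{-1/2}h(t),\,t^{1/2}\dot h(t))$ satisfies
\[
|\mathbf h(t)|\lesssim|\mathbf h(t')|\qquad\text{for all }t,t'\in[t_*,T].
\]
\end{Lemma}
\begin{proof}[{\bf Proof}]
Below, $c$ denotes positive constants depending on $\gamma$ and $\delta$.

$\bullet$ \textbf{Step 1: One beam dominates.} Let $k>k_0$ and $t\in I_k\cap[t_*,T]$. Put $g_l=m_l^{1/2}D_l^{-1-\gamma/2}$ and $g_*=\sum_{l\neq k}g_l$. We have $(1-\gamma/4)(\gamma+2)=2+\gamma\beta$. So \eqref{par}, \eqref{dist} and \eqref{mass} give
\begin{equation}\label{gk}
t_k\int_\R g_k^2\,dt\lesssim1,\qquad\int_\R|t-t_k|\,g_k^2\,dt\lesssim t_k^{\delta-\beta},\qquad t_k\int_{I_k}g_*^2\,dt\lesssim t_k^{-\gamma\beta}.
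\end{equation}
By \eqref{boot} and \eqref{vflat}, $\|\psi_2-v\fl\|_2\lesssim t^{-4}$. Hence $b\lesssim g_k^2+g_*^2+t^{-4}$, which proves the first assertion.

Put $\cK_1=\cK_2=\frac12(\partial_1^2+\partial_2^2)K$ and $\cK_3=\partial_3^2K$. These functions are invariant. By \eqref{Kr} and \eqref{vflat},
\[
a_\nu=\int\cK_\nu|v\fl|^2\,dy+O(t^{-4}).
\]
On the support of $v_k\fl$ we have $\cK_\nu=\cK_\nu(x_k(t))+O(\eta_k^{1/2}D_k^{-\gamma-2})$. Expanding $|v\fl|^2$, we obtain
\[
a_\nu(t)=m_k\cK_\nu(x_k(t))+O\big(\eta_k^{1/2}g_k^2+g_kg_*+g_*^2+t^{-4}\big).
\]
By \eqref{gk} and the Cauchy-Schwarz inequality, the integral of the error over $I_k\cap[t_*,T]$ is $O(t_k^{-1-c})$.

$\bullet$ \textbf{Step 2: The strength of a lens.} For $y=(y_1,0,y_3)\neq0$ and $\nu=1,3$ we have
\[
\int_\R\partial_\nu K(y+s\mathbf e)\,ds=-c_\gamma y_\nu|y|^{-\gamma-1}.
\]
Differentiating at $y=\mathbf n$ gives
\[
\int_\R\partial_\nu^2K(\mathbf n+s\mathbf e)\,ds=c_\gamma\big((\gamma+1)n_\nu^2-1\big),\qquad\nu=1,3 .
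\]
The corresponding integral for $\nu=2$ vanishes. By homogeneity and \eqref{mass}, the numbers $\kappa_{\nu,k}=t_km_k\int_\R\cK_\nu(x_k(t))\,dt$ are
\[
\begin{array}{c|cc}
&\nu=1,2&\nu=3\\ \hline
k\text{ even}&\kappa&-2\kappa/\gamma\\
k\text{ odd}&-(2-\gamma)\kappa/(2\gamma)&\kappa
\end{array}
\]
Suppose that $I_k\subset[t_*,T]$, and put $A(\theta)=t_k^2a_\nu(t_k\theta)$ for $\frac12\leq\theta\leq2$. Step 1 and \eqref{gk} give
\begin{equation}\label{thin}
\int|A|\,d\theta\lesssim1,\qquad\int|\theta-1||A|\,d\theta\lesssim t_k^{-c},\qquad\int A\,d\theta=\kappa_{\nu,k}+O(t_k^{-c}).
\end{equation}

$\bullet$ \textbf{Step 3: Transfer matrices.} In the variable $\theta$ the equation is $h''+Ah=0$, that is,
\[
h(\theta)=h(\tfrac12)+(\theta-\tfrac12)h'(\tfrac12)-\int_{1/2}^\theta(\theta-\theta')A(\theta')h(\theta')\,d\theta' .
\]
Take data of size one. Gronwall's lemma bounds $h$ and $h'$. By \eqref{thin}, the integral is $O(t_k^{-c})$ at $\theta=1$. At $\theta=2$, the integral and its derivative both equal $\kappa_{\nu,k}h(1)+O(t_k^{-c})$. Therefore
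\[
\mathbf h(2t_k)=\big(\mathsf F\,\mathsf N(\kappa_{\nu,k})\,\mathsf F+O(t_k^{-c})\big)\mathbf h(t_k/2).
\]
Here $\mathsf F$ is the matrix of free flight from $t$ to $2t$, which does not depend on $t$, and
\[
\mathsf F^2=\begin{pmatrix}1/2&3/2\\0&2\end{pmatrix},\qquad\mathsf N(a)=\begin{pmatrix}1&0\\-a&1\end{pmatrix}.
\]
For each $\nu$, the limiting matrix for two consecutive intervals is conjugate to $\mathsf F^2\mathsf N(\kappa)\mathsf F^2\mathsf N(\kappa')$, with $-2\kappa/\gamma\leq\kappa'<0$. It has determinant one, and its trace is
\[
\tfrac14(5-3\kappa)(5-3\kappa')-2 .
\]
We have $5-3\kappa=\gamma/2$ and $5<5-3\kappa'<5+10/\gamma$. So the trace lies in $(-2,\frac12)$, and the matrix is conjugate to a rotation.

The errors $O(t_k^{-c})$ are summable in $k$, so products of consecutive transfer matrices are uniformly bounded. They have determinant one, so their inverses are bounded too. On a part of a single interval $I_k$ we use the first assertion and Gronwall's lemma.
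\end{proof}

\begin{Lemma}\label{core}
Assume \eqref{boot}. Then the functions $U(t,y)=t^{3/4}u(t,\sqrt t\,y)$, $t_*\leq t\leq T$, lie in a bounded subset of the Schwartz space which does not depend on $n$ or $t_*$.
\end{Lemma}
\begin{proof}[{\bf Proof}]
For $|x|\leq2\ell$ and $|\alpha|\geq3$, \eqref{Kr} gives $|\partial^\alpha\Psi|\lesssim b\,t^{-\lambda(|\alpha|-2)}$. By Taylor's formula,
\begin{equation}\label{Rb}
\|\partial^\alpha R\|_\infty\lesssim_\alpha b\,t^{-\lambda}\ell^{3-|\alpha|}\qquad\text{for all }\alpha.
\end{equation}
Thus $t^{j/2}\|\partial_\nu^jR\|_\infty\lesssim t\,b(t)\,t^{-\delta/2}$ for $j\geq1$. By Lemma \ref{hill}, this has a bounded integral over $[t_*,T]$.

Fix $t'\in[t_*,T]$, and let $h$ solve $\ddot h+a_\nu h=0$ with $\mathbf h(t')=(1,0)$ or $(0,-1)$. By Lemma \ref{hill}, $|h|\lesssim t^{1/2}$ and $|\dot h|\lesssim t^{-1/2}$. So $Z=hp_\nu-\dot hx_\nu$ satisfies $\|Z(T)^ju(T)\|_2\lesssim_j1$, and Lemma \ref{mom} applies with $\rho=1$. Since $Z(t')$ is $\sqrt{t'}\,p_\nu$ or $x_\nu/\sqrt{t'}$, we obtain
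\[
\|\partial_\nu^jU(t')\|_2+\|y_\nu^jU(t')\|_2\lesssim_j1
\]
for all $\nu$ and $j$. These seminorms define the Schwartz topology.
\end{proof}

\subsection{Estimates for the error}\label{err}

\begin{proposition}\label{L2}
If $T_0$ is large enough, then \eqref{boot} holds on $[T_0,T]$, and $\|r(t)\|_2=O(t^{-\infty})$ there.
\end{proposition}
\begin{proof}[{\bf Proof}]
Let $t_*\geq T_0$ be minimal such that \eqref{boot} holds on $[t_*,T]$. By \eqref{Bform},
\begin{equation}\label{req}
\begin{aligned}
i\partial_tr_1&=(-\tfrac12\Delta+B[\psi_2])r_1+F_1,&\qquad F_1&=B[\psi_2]u-Vu,\\
i\partial_tr_2&=(-\tfrac12\Delta+B[\psi_1])r_2+F_2,&F_2&=B[\psi_1]v-\textstyle\sum_k\Phi_kv_k .
\end{aligned}
\end{equation}
The operators in brackets are self-adjoint, so $|\frac d{dt}\|r\|_2|\leq\|F\|_2$.

Let $u\fl$ be the restriction of $u$ to $\{|x|\leq\ell\}$. By Lemma \ref{core}, $\|\langle x\rangle^2(u-u\fl)\|_2=O(t^{-\infty})$. The operators $B[\psi_j]$ and $\Phi_k$ are uniformly bounded, and $|V|\lesssim\langle x\rangle^2$. So, up to $O(t^{-\infty})$ in $L^2$,
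\begin{align*}
F_1&=\big((K-K_{t^\lambda})*|\psi_2|^2\big)u\fl-\big(K*(\overline{\psi_2}u\fl)\big)\psi_2,\\
F_2&=\textstyle\sum_k\big((K-K_{D_k})*|\psi_1|^2\big)v_k\fl-\big(K*(\overline{\psi_1}v\fl)\big)\psi_1 .
\end{align*}
Put $r\fl=(\psi_1-u\fl,\ \psi_2-v\fl)$. Then $\|r\fl-r\|_2=O(t^{-\infty})$. Also $\|r\fl\|_6\lesssim1$, so $\|r\fl\|_3\lesssim\|r\fl\|_2^{1/2}$. The norms of $u\fl$ and $\sum_k|v_k\fl|$ in $L^2\cap L^\infty$ are bounded.

$\bullet$ \textbf{The direct terms.} By \eqref{vflat} and $\ell\leq t^\lambda/16$, the function $v\fl$ vanishes within distance $t^\lambda/8$ of the support of $u\fl$. Likewise $u\fl$ vanishes within distance $D_k/8$ of the support of $v_k\fl$. By \eqref{Kr}, we may replace $\psi_j$ by $r_j\fl$ in the direct terms. By \eqref{tri}, they are $O(\|r\fl\|_2^{3/2})$.

$\bullet$ \textbf{The exchange terms.} Since $u\fl v\fl=0$, these are, up to sign,
\[
\big(K*(\overline{r_2\fl}u\fl)\big)(v\fl+r_2\fl)\qquad\text{and}\qquad\big(K*(\overline{r_1\fl}v\fl)\big)(u\fl+r_1\fl).
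\]
The parts that are quadratic in $r\fl$ are $O(\|r\fl\|_2^{3/2})$ by \eqref{tri}. For the linear parts, note that $\overline{r_2\fl}u\fl$ and $\overline{r_1\fl}v\fl$ satisfy $f\circ S=-if$ and $f\circ S=if$ respectively. The two cases of Lemma \ref{multi}(2), with $\varrho=t^\lambda/4$, bound these parts by
\[
C\,t^{-3q\delta/4}\|r\fl\|_2\leq C\,t^{-1}\|r\fl\|_2 .
\]

Using \eqref{boot} for the terms of order $3/2$, we conclude that
\begin{equation}\label{Fb}
\|F(t)\|_2\leq C_*t^{-1}\|r(t)\|_2+C_Mt^{-M}\qquad\text{on }[t_*,T]
\end{equation}
for every $M$, with $C_*$ independent of $M$. As $r(T)=0$, Gronwall's lemma gives, for $M>C_*+1$,
\[
\|r(t)\|_2\leq C_M\int_t^T(t'/t)^{C_*}(t')^{-M}\,dt'\lesssim_Mt^{1-M}.
\]
Fix one such $M\geq6$. If $T_0$ is large, we get $\|r(t)\|_2\leq\frac12t^{-4}$ on $[t_*,T]$. By continuity, $t_*=T_0$.
\end{proof}

\begin{proposition}\label{Hs}
For each integer $s\geq3$ there is $T_s\geq T_0$, independent of $n$, such that $\|r(t)\|_{H^s}=O(t^{-\infty})$ on $[T_s,T]$.
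\end{proposition}
\begin{proof}[{\bf Proof}]
Let $\widetilde\psi=(u,v)$ and $P=(Vu,\sum_k\Phi_kv_k)$. Both are bounded in every Sobolev space, by \eqref{vflat}, Lemma \ref{core}, \eqref{Rb} and $|a_\nu|\lesssim t^{-1}$. By \eqref{Vform},
\[
i\partial_tr=(-\tfrac12\Delta+\cV)r+G,\qquad G=\cV\widetilde\psi-P .
\]
Comparison with \eqref{req} gives $\|G\|_2\lesssim\|F\|_2+\|r\|_2$. This is $O(t^{-\infty})$ by \eqref{Fb} and Proposition \ref{L2}.

Put $y(t)=\|r(t)\|_{H^s}$. Since $\gamma+1<3$, we have $K\in W^{1,1}+C_b^\infty$. Hence the norm of $\cV$ in $H^{s+1}+W^{s+1,\infty}$ is $O((1+y)^2)$. It follows that
\[
\|G\|_{H^{s+1}}\lesssim(1+y)^2,\qquad\|[\partial^\alpha,\cV]r\|_2\lesssim(1+y)^2\|r\|_{H^{s-1}}\quad(|\alpha|\leq s).
\]
We interpolate $\|G\|_{H^s}$ between $L^2$ and $H^{s+1}$, and $\|r\|_{H^{s-1}}$ between $L^2$ and $H^s$. As $\cV$ is Hermitian, the energy estimate gives
\[
|\dot y|\leq C_{s,M}\,t^{-M}(1+y)^3,\qquad y(T)=0,
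\]
for every $M$. The case $M=2$ shows that $y\leq1$ on $[T_s,T]$ for a suitable $T_s$. The general case then gives the claim.
\end{proof}

\begin{Lemma}\label{tail}
For large $\varrho$ we have $\|\psi(0)\|_{L^2(|x|\geq2\varrho)}\lesssim\varrho^{-2\mu/(4-\gamma)}$.
\end{Lemma}
\begin{proof}[{\bf Proof}]
By \eqref{Vform}, $\partial_t|\psi|^2=-\nabla\cdot\operatorname{Im}(\overline\psi\cdot\nabla\psi)$. With the $H^1$ bound, this gives
\[
\Big|\frac d{dt}\big\|(1-\chi(x/\varrho))\psi\big\|_2\Big|\lesssim\varrho^{-1}.
\]
Take $t=\min\{\sqrt\varrho,T\}$, which is at least $T_0$ for large $\varrho$. Then
\[
\|\psi(0)\|_{L^2(|x|\geq2\varrho)}\leq\|\psi(t)\|_{L^2(|x|\geq\varrho)}+C\varrho^{-1/2}.
\]
If $t=T$, the first term on the right vanishes, because $\psi(T)$ is supported in $\{|x|\leq4T\}$.

If $t=\sqrt\varrho$, then $\psi(t)=(u\fl,v\fl)+O(\varrho^{-\infty})$ in $L^2$, and $u\fl=0$ for $|x|\geq\varrho$. Also $v_k\fl=0$ there unless $\varrho\leq2D_k(t)\leq4t_k^{1-\gamma/4}+2\sqrt\varrho$. This condition implies $t_k^{1-\gamma/4}\geq\varrho/8$. By \eqref{mass}, the sum of $m_k^{1/2}$ over such $k$ is $O(\varrho^{-2\mu/(4-\gamma)})$. Since $2\mu/(4-\gamma)<1/2$, the lemma follows.
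\end{proof}

\subsection{Passage to the limit}\label{limit}

\begin{proof}[{\bf Proof of Theorem \ref{main} for $N=2$}]
Denote by $\psi^{(n)}$, $U^{(n)}$, $r^{(n)}$ the objects constructed above. By Lemmas \ref{schauder} and \ref{tail}, a subsequence of $\psi^{(n)}(0)$ converges in $L^2$. The limit $\psi_0$ is orthonormal. It satisfies the bound of Lemma \ref{tail}, so it belongs to $(H^{0,\sigma})^2$ by \eqref{mu}. Let $\psi$ be the solution with data $\psi_0$. By Proposition \ref{gwp}, $\psi^{(n)}(t)\to\psi(t)$ in $L^2$ for every $t$, along the subsequence.

By Proposition \ref{Hs}, $\psi^{(n)}(T_s)$ is bounded in $H^s$. Hence $\psi(T_s)\in H^s$, and so $\psi\in C(\R;H^s)$ for every $s$.

For each $t\geq T_0$, let $U(t)$ be a limit point of $U^{(n)}(t)$ in the Schwartz space; it exists by Lemma \ref{core}. Then $\|U(t)\|_2=1$, and the $U(t)$ form a bounded set. The function $r_1(t)=\psi_1(t)-t^{-3/4}U(t,\cdot/\sqrt t)$ is an $L^2$ limit point of $r_1^{(n)}(t)$. So it is $O(t^{-\infty})$ in $H^s$ for $t\geq T_s$. For $1\leq t<T_0$ we put $U(t)=\phi$. On $[1,T_s]$ the required bound holds because $\psi\in C(\R;H^s)$. This proves (1).

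By \eqref{vflat} and Proposition \ref{L2}, the norm of $\psi_2^{(n)}(t)$ on $\{|x|<t^\lambda/4\}$ is $O(t^{-\infty})$. This passes to the limit and gives (2) with $\delta_0=\delta/2$.
\end{proof}

\subsection{More than two particles}\label{many}

\begin{proof}[{\bf Proof of Theorem \ref{main} for $N\geq3$}]
Now $\gamma\geq1$. We keep $\psi_1$ and $\psi_2$ as before, and give each further orbital a single beam of mass one.

$\bullet$ \textbf{The new beams.} Choose distinct angles $\vartheta_3,\dots,\vartheta_N\in(\vartheta,\pi/2)$. The beam of orbital $j\geq3$ has the parameters $t_{k_0},L_{k_0},W_{k_0}$, with $\mathbf n=(1,0,0)$ and $\mathbf e=(0,\cos\vartheta_j,\sin\vartheta_j)$. The latitude of its centre tends to $\vartheta_j$ as $t\to\infty$. The centres of all beams of $\psi_2$ have latitude at most $\vartheta$ in absolute value, and $S$ preserves the absolute value of the latitude.

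So there is $c_1>0$, depending only on the angles, with the following property when $k_0$, and then $T_0$, are large. If $t\geq T_0$, and $x,y$ lie in images under powers of $S$ of balls belonging to two different orbitals $j,l\geq2$, then
\begin{equation}\label{sep}
|x-y|\geq c_1\max\{|x|,|y|\}\gtrsim t .
\end{equation}
The last inequality holds because one of the two orbitals is new. The $4q$ images of each new ball are disjoint, as before. We take $c_0=\min\{1/16,c_1/8\}$ in the definition of $K_\varrho$, before choosing $k_0$.

$\bullet$ \textbf{The fixed point.} For a beam of orbital $j\geq2$, replace $|\psi_1|^2$ in \eqref{Phik} by $\sum_{l\neq j}|\psi_l|^2$. Condition \eqref{Phi} still holds. Symmetrize the new beams as before, and let $v^{(j)}$ be the sum of the beams of orbital $j$. Schauder's theorem on $\mathcal E^{N-1}$ gives a solution with $\psi_j(T)=v^{(j)}(T)$ for all $j\geq2$. These functions have disjoint supports, so $\psi$ is orthonormal. Put $r_j=\psi_j-v^{(j)}$.

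$\bullet$ \textbf{The focusing.} In $\Psi$ and $b$, replace $|\psi_2|^2$ by $\sum_{l\geq2}|\psi_l|^2$. The new beams are at distance $D_{k_0}(t)$ from the origin. They only add $O(D_{k_0}^{-1-\gamma/2})$ to $g_*$, so \eqref{gk} and Lemmas \ref{hill} and \ref{core} are unchanged.

$\bullet$ \textbf{The error.} In Proposition \ref{L2}, the interaction of $\psi_1$ with each $\psi_j$, $j\geq2$, is estimated as before. Consider the interaction of two different orbitals $j,l\geq2$. By \eqref{sep} and the choice of $c_0$, the direct terms are again $O(\|r\fl\|_2^{3/2})$. So are the exchange terms that are quadratic in $r\fl$. The only other terms satisfy, by \eqref{sep},
\[
\Big\|\big(K*(\overline{r_l\fl}\,v^{(j)\flat})\big)v^{(l)\flat}\Big\|_2\lesssim t^{-\gamma}\|r\fl\|_2\leq t^{-1}\|r\fl\|_2 .
\]
Hence \eqref{Fb} holds with a larger $C_*$. This is the only use of $\gamma\geq1$. Proposition \ref{Hs}, Lemma \ref{tail} and the passage to the limit are unchanged.
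\end{proof}

\subsection{Consequences}\label{cons}

\begin{proof}[{\bf Proof of Theorem \ref{noscat}}]
Normalize the Fourier transform to be unitary. Either convergence would imply that $|\widehat\psi(s_n,\xi)|^2$, respectively $s_n^3|\psi(s_n,s_n\xi)|^2$, converges in $L^1$ to $|f(\xi)|^2$. The integrals of these densities over $\{|\xi|\leq s_n^{-1/4}\}$ would then tend to zero. But Theorem \ref{main}(1) gives
\[
\int_{|\xi|\leq t^{-1/4}}|\widehat{\psi_1}(t,\xi)|^2\,d\xi\to1,\qquad\int_{|x|\leq t^{3/4}}|\psi_1(t,x)|^2\,dx\to1,
\]
a contradiction.

For $0<a<1$, the function $a^{(5-\gamma)/2}\psi(a^2t,ax)$ also solves \eqref{hf}, and the same argument applies to it. Its initial norm in $H^s\cap H^{0,\sigma}$ is $O(a^{1-\gamma/2-\sigma})$. This tends to zero with $a$, since $\sigma_\gamma<1-\gamma/2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{growth}}]
For $p\geq2$ we have $H^\infty\subset\widehat L^p\subset L^p$. Let $p<2$. The condition on $p$ is equivalent to $3(\frac1p-\frac12)<\sigma_\gamma$, and we choose $\sigma$ strictly between these two numbers. Then $H^{0,\sigma}\subset L^p\subset\widehat L^p$, by the inequalities of H\"older and Hausdorff-Young.

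By Theorem \ref{main}(1), there is $C$ such that $\widehat{\psi_1}(t)$ has $L^2$ norm at least $1/2$ on $\{|\xi|\leq Ct^{-1/2}\}$ for large $t$. H\"older's inequality gives
\[
\tfrac12\lesssim t^{-\frac32(\frac1p-\frac12)}\|\psi_1(t)\|_{\widehat L^p}.
\]
Finally, $e^{-it\Delta/2}$ is an isometry of $\widehat L^p$ and $\|\cdot\|_{\widehat L^p}\lesssim\|\cdot\|_{L^p}$.
\end{proof}

\section{Further remarks}\label{fr}
\begin{enumerate}
\item Two electrons of opposite spin satisfy $i\partial_t\psi_j+\frac12\Delta\psi_j=(K*|\psi_l|^2)\psi_j$, where $\{j,l\}=\{1,2\}$. Theorem \ref{main} holds for this system too. The proof is the same, with the exchange terms erased.

\item The construction relies on the absence of self-interaction. It does not apply to the scalar Hartree equation or to the reduced Hartree-Fock equations. We do not know whether all their finite energy solutions scatter, in the usual or the modified sense, when $\gamma<2$.

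\item We do not claim that $\sigma_\gamma$ is the exact threshold for asymptotic completeness in $H^{0,\sigma}$. Orthonormal systems with $N\geq3$ and $\gamma<1$ are also not covered, because the exchange rate $t^{-\gamma}$ in Subsection \ref{many} is then too large for our estimate.
\end{enumerate}

\end{document}
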